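\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Moderate deviations and weak uniqueness for recursive stochastic algorithms with discontinuous statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study recursive stochastic algorithms near an equilibrium at which the covariance of the noise is discontinuous. The discontinuities may form any semialgebraic set, or more generally any set definable in an o-minimal structure. We show that the martingale problem for a uniformly elliptic diffusion matrix of this kind is well posed in every dimension, which extends the theorem of Bass and Pardoux beyond polyhedra. We then prove a central limit theorem and a sample path moderate deviation principle for the algorithm. The rate function has integral form and depends on the noise only through its covariance. In contrast with the continuous case, it can change with the choice of scaling.
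\end{abstract}

\section{Introduction}

The subject of this paper is the $\R^d$-valued recursion
\begin{equation}\label{eq:X}
X^n_{i+1}=X^n_i+\frac1n b(X^n_i)+\frac1n\upsilon_i(X^n_i),
\end{equation}
driven by independent and identically distributed (iid) centered random vector fields $\upsilon_i$, and its piecewise linear interpolation with $X^n(i/n)=X^n_i$. Let $a(n)\to0$ and $a(n)\sqrt n\to\infty$. When $b$ is smooth and the law of $\upsilon_i(x)$ is continuous in $x$, Dupuis and Johnson \cite{DJ} showed that the deviation from the noiseless trajectory, magnified by $a(n)\sqrt n$, obeys a large deviation principle. The rate function is quadratic and is the same for all $a(n)$.

Continuity fails for algorithms that make decisions. Suppose that a block of coordinates is drawn with probabilities that depend on which of several scores is largest, and is then moved along a noisy gradient. The covariance $A(x)$ of the noise then jumps wherever two scores tie. Such jumps matter when the noiseless trajectory stays in the discontinuity set, and we treat the basic instance, an equilibrium placed at the origin. This instance arises naturally. If the scores are the squared norms of the blocks of $Hx$ for a matrix $H$, then all of them tie at the origin, and $A$ jumps across a family of intersecting quadrics.

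We allow $A$ to be piecewise continuous on any finite semialgebraic partition, and somewhat more (see Condition \ref{cond:main}). The interfaces may be curved, singular, and tangent to one another. Apart from its covariance, the law of the noise need have no regularity in $x$, and it may be supported on a lattice. There are three main results. The stochastic differential equation with diffusion matrix $A$ is unique in law (Theorem \ref{th:unique}). The process $\sqrt nX^n$ converges to the solution of such an equation (Theorem \ref{th:clt}). Finally,
\[
Y^n=a(n)\sqrt n\,X^n
\]
satisfies a large deviation principle on $C([0,1]:\R^d)$ with a rate function of integral form (Theorem \ref{th:mdp}).

The proof must deal with two issues that do not arise for continuous statistics. The first is that over time intervals of length $a(n)^2$ the process $Y^n$ resembles a diffusion with a discontinuous matrix, and for $d\ge3$ such a diffusion need not be determined by its coefficients \cite{Nad,Saf2}. We prove uniqueness one stratum of the discontinuity set at a time. If two solutions had different resolvents, the difference would attain its maximum on the stratum. A lower bound on the probability of escaping from the stratum shows that the difference falls away from its maximum at least like a power $\alpha$ of the distance, up to an arbitrarily small loss in the exponent. A Liouville theorem shows that each resolvent is regular to an order strictly larger than $\alpha$, and these statements are incompatible.

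The second issue is that the environment seen on this short time scale changes with $n$. Curved interfaces are not invariant under dilation, so subadditivity is unavailable. The effect is real: in Example \ref{ex:cusp} the central limit is a standard Brownian motion, yet the rate function changes as $a(n)$ crosses $n^{-1/6}$. We compare probabilities with the costs of a deterministic shortest path problem. We then show that shortest path costs built from definable data are uniformly approximable by definable functions (Theorem \ref{th:chain}), which forces them to converge.

We do not treat degenerate covariances, which \cite{DJ} allows, nor noiseless trajectories that move along an interface. On the discontinuity set the local rate is given by a limit (Construction \ref{con}) and not in closed form.

Earlier work falls into three groups. Moderate deviations for martingales, as in \cite{Dem,Dje}, require the quadratic variation to have a deterministic limit, which fails here. For large deviations with discontinuous statistics there is a general upper bound \cite{DEW}, and there are complete results for one interface \cite{AH,BDE,CS,DE} and for partially homogeneous queueing models \cite{DE2,Ign}. The related Hamilton--Jacobi theory is presented in \cite{BC}. Weak uniqueness is known for continuous matrices \cite{SV}, for matrices that are constant on finitely many polyhedra \cite{BP}, for very small discontinuity sets \cite{CEF,Saf1}, for a single smooth interface \cite{KK}, and in the further cases of \cite{Kry04}. To our knowledge it was open for general curved interfaces that meet along sets of positive dimension. Our treatment of an isolated singular point follows the ideas of \cite{BP,CEF}, and the use of Liouville theorems to obtain regularity is a standard method \cite{Sim}. Theorem \ref{th:chain} is in the spirit of the approximation of geodesic distances by Kurdyka and Orro \cite{KO}.

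Section 2 states the assumptions and results. Sections 3 and 4 prove the uniqueness theorem and the theorem on shortest paths, and are independent of each other. Section 5 proves the central limit theorem and the estimates for one block of steps. Sections 6 and 7 give the upper and lower bounds, and Section 8 identifies the rate function.

\section{Background and Notation}

Let $\mu_x$ be the stochastic kernel giving the law of $\upsilon_i(x)$. It has mean zero, and we set
\[
H_c(x,\alpha)\doteq\log\int e^{\langle\alpha,y\rangle}\mu_x(dy),\qquad A(x)\doteq\int yy^T\mu_x(dy).
\]
The Euclidean norm is $|\cdot|$, the closed ball is $\B(x,r)$, and $\B_r=\B(0,r)$.

Fix an o-minimal structure on the real field. The word \emph{definable} refers to this structure, and may be read throughout as ``semialgebraic.'' We use the following facts from \cite{vdD}. Definability is preserved by first order constructions, such as closures, infima and limits. A definable function of one variable is piecewise continuous and monotone. Definable sets and maps admit $C^1$ cell decompositions. The dimension of a definable set can be computed from the dimensions of its fibers, and $\dim(\bar E\setminus E)<\dim E$ for nonempty $E$.

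\begin{condition}\label{cond:main}
\leavevmode
\begin{itemize}
\item For some $\lambda_0>0$, $H_c(x,\alpha)$ is bounded on $\R^d\times\B_{\lambda_0}$.
\item There are a definable map $\theta$ from $\R^d$ into a compact set $\Theta\subset\R^p$, and bounded continuous matrix valued functions $G$ and $F$ on $\R^d\times\Theta$, such that
\[
A(x)=G(x,\theta(x)),\qquad b(x)=F(x,\theta(x))\,x .
\]
The matrices $G$ are symmetric and uniformly positive definite.
\end{itemize}
\end{condition}

In the piecewise continuous case $\theta(x)$ is the label of the piece containing $x$. Maps such as $x/|x|$ are also allowed. The functions $G$ and $F$ need not be definable, so any $b$ with a bounded continuous derivative and $b(0)=0$ is covered.

\begin{condition}\label{cond:scale}
The sequence $a(n)>0$ satisfies $a(n)\to0$ and $a(n)\sqrt n\to\infty$. In addition, either $\theta(tx)=\theta(x)$ for all $t>0$ and all $x$, or $a$ is the restriction to the integers of a definable function.
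\end{condition}

For example, $a(n)=n^{-\gamma}$ is semialgebraic for rational $\gamma\in(0,1/2)$. In the structure generated by the exponential function one may use any real exponent in this range, as well as logarithmic factors.

The limit $\theta_0(y)\doteq\lim_{r\downarrow0}\theta(ry)$ exists for every $y$. Let
\[
A_0(y)\doteq G(0,\theta_0(y)),\qquad b_0(y)\doteq F(0,\theta_0(y))\,y .
\]
Call $y$ a \emph{Gaussian point} if $\theta(ry')\to\theta_0(y)$ as $r\downarrow0$ and $y'\to y$. By Lemma \ref{lem:limits}(a) below, all points outside a definable set of dimension less than $d$ are Gaussian. If $\theta$ is continuous at the origin then every point is Gaussian.

\begin{definition}
A sequence $\{Y^n\}$ satisfies the large deviation principle (LDP) with sequence $\eps(n)$ and rate function $I$ if $I$ has compact level sets and, for each Borel set $E$,
\[
-\inf_{E^\circ}I\le\liminf_{n\to\infty}\eps(n)\log P(Y^n\in E)\le\limsup_{n\to\infty}\eps(n)\log P(Y^n\in E)\le-\inf_{\bar E}I .
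\]
\end{definition}

\begin{theorem}\label{th:mdp}
Assume Conditions \ref{cond:main} and \ref{cond:scale}, and suppose that the deterministic initial values $Y^n(0)$ converge to $y_0$. Then $\{Y^n\}$ satisfies the LDP on $C([0,1]:\R^d)$ with sequence $a(n)^2$ and rate function
\[
I(\phi)=\int_0^1L(\phi(t),\dot\phi(t))\,dt
\]
if $\phi$ is absolutely continuous and $\phi(0)=y_0$, and $I(\phi)=\infty$ otherwise. The Borel function $L$ is determined by $\theta$, $G(0,\cdot)$, $F(0,\cdot)$ and $a(\cdot)$, and does not depend on $a(\cdot)$ under the first alternative of Condition \ref{cond:scale}. At every Gaussian point $y$,
\begin{equation}\label{eq:gauss}
L(y,\beta)=\tfrac12\big\langle\beta-b_0(y),A_0(y)^{-1}(\beta-b_0(y))\big\rangle .
\end{equation}
\end{theorem}

The first ingredient in the proof is the following theorem, in which $b$ is arbitrary.

\begin{theorem}\label{th:unique}
Let $A(x)=G(x,\theta(x))$ with $G$ and $\theta$ as in Condition \ref{cond:main}, and let $b$ be Borel measurable with at most linear growth. Then for every initial point the equation
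\[
dZ=b(Z)\,dt+A^{1/2}(Z)\,dW
\]
has a weak solution, and the solution is unique in law.
\end{theorem}

\begin{theorem}\label{th:clt}
Assume Condition \ref{cond:main} and $\sqrt nX^n_0\to y_0$. Then $\sqrt nX^n$ converges in distribution in $C([0,1]:\R^d)$ to the solution of $dZ=b_0(Z)\,dt+A_0^{1/2}(Z)\,dW$, $Z(0)=y_0$.
\end{theorem}

The second ingredient is deterministic. Call a real function on a definable set \emph{tame} if for each $\eta>0$ its domain has a finite partition into definable sets on each of which its oscillation is at most $\eta$. Bounded definable functions are tame, and so are uniform limits of tame functions and continuous functions of finitely many tame functions. A tame function on $(0,1]$ has a limit at $0$, since one set of each partition contains an interval $(0,\eps_0)$.

Let $(E_s)$ be a definable family of subsets of $\R^D$. A \emph{cost} on it is a function $\rho_s(x,y)$, $x,y\in E_s$, such that
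\[
K^{-1}|x-y|\le\rho_s(x,y)\le K|x-y|
\]
for some $K$ independent of $s$. No symmetry is assumed. The cost is \emph{tame} if $\rho_s(x,y)/|x-y|$ is a tame function of $(s,x,y)$ on $\{x\ne y\}$. Equivalently, for each $\eta>0$ it is within a factor $e^\eta$ of a definable cost. For a definable family $C_s\subset E_s$, let
\[
\rho^C_s(x,y)\doteq\inf\Big\{\sum_{i=0}^{m-1}\rho_s(x_i,x_{i+1}):\ m\ge1,\ x_0=x,\ x_m=y,\ x_1,\dots,x_{m-1}\in C_s\Big\}.
\]

\begin{theorem}\label{th:chain}
If $\rho$ is a tame cost, then so is $\rho^C$.
\end{theorem}

We can now describe $L$. From here on
\[
\eps=a(n)^2,\qquad r=\frac1{a(n)\sqrt n},
\]
whenever these letters are used together with $n$. By Condition \ref{cond:scale} there is a definable function $\bar r:(0,1]\to(0,\infty)$ with $\theta(ry)=\theta(\bar r(\eps)y)$ for all $y$ and all large $n$. Under the first alternative we take $\bar r=1$. Under the second, $a$ is eventually strictly monotone, and we express $r$ as a function of $\eps$.

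\begin{construction}\label{con}
Fix $R_0<\infty$ and let $\pi$ be the nearest point projection onto $\B_{R_0}$. Set
\[
\vartheta_\eps(y)=(\vartheta^1_\eps(y),\vartheta^2_\eps(y))\doteq\big(\theta(\bar r(\eps)\pi y),\pi y\big).
\]
Let $Z^\eps$ be the diffusion whose covariance and drift at $z$ are $G(0,\vartheta^1)$ and $F(0,\vartheta^1)\vartheta^2$, where $\vartheta=\vartheta_\eps(\eps z)$. It is well defined by Theorem \ref{th:unique}. Fix a continuous $g$ with $1_{\B_1}\le g\le1_{\B_2}$, and for integers $N\ge2$ put
\[
p^\eps_N(z,z')\doteq E_z\,g(Z^\eps(N)-z').
\]
For large $K$ and space-time points $\xi=(t,y)$, $\xi'=(t',y')$, define
\[
\rho_\eps(\xi,\xi')\doteq
\begin{cases}
\min\{K|\xi'-\xi|,\ -\eps\log p^\eps_N(y/\eps,y'/\eps)\}&\text{if }t'-t=N\eps,\\
K|\xi'-\xi|&\text{otherwise.}
\end{cases}
\]
Let $d_\eps(\xi,\xi')$ be the infimum of the sum of $\rho_\eps$ over all finite chains from $\xi$ to $\xi'$ in $\R^{1+d}$. We show in Section 5 that $D^{K,N}\doteq\lim_{\eps\downarrow0}d_\eps$ exists. Finally, let $D^K\doteq\limsup_{N\to\infty}D^{K,N}$ and
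\begin{equation}\label{eq:JL}
J(t,y,y')\doteq\sup_KD^K\big((0,y),(t,y')\big),\qquad
L_{R_0}(y,\beta)\doteq\liminf_{h\downarrow0,\ \beta'\to\beta}\frac{J(h,y,y+h\beta')}{h}.
\end{equation}
The function in Theorem \ref{th:mdp} is $L(y,\beta)=L_{\lfloor|y|\rfloor+1}(y,\beta)$.
\end{construction}

We end this section with two facts about limits of definable maps. Say that $f_k\to f$ \emph{continuously off} a closed set $\mathcal N$ if $f_k(z_k)\to f(z)$ whenever $z_k\to z\notin\mathcal N$. In that case $f$ is continuous off $\mathcal N$.

\begin{lemma}\label{lem:limits}
\leavevmode
\begin{enumerate}
\item[(a)] Let $\Psi$ be a bounded definable map on $U\times(0,\infty)$, with $U\subset\R^m$ open. For all $y\in U$ outside a closed definable set of dimension less than $m$, $\Psi(y',r)$ has a limit as $(y',r)\to(y,0)$.
\item[(b)] Any sequence drawn from a uniformly bounded definable family of maps on $\R^d$ has a subsequence that converges to a definable map, continuously off a closed definable set of dimension less than $d$.
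\end{enumerate}
\end{lemma}

\begin{proof}
(a) By cell decomposition, each $y$ outside a definable set of dimension less than $m$ has a neighborhood $U'$ such that $\Psi$ is continuous on some $U'\times(0,r_0)$. The set of cluster values of $\Psi$ at $(y,0)$ is then connected. These cluster sets are fibers of the frontier of the graph of $\Psi$, which has dimension at most $m$. Hence, for $y$ outside a further set of dimension less than $m$, they are finite and so are single points.

(b) A Hausdorff limit of compact members of a definable family is definable, and its dimension does not exceed the largest dimension of those members \cite{vdD2,LS}. Identify $\R^d$ definably with an open ball, and apply this fact along a subsequence to the closures of the graphs and to the closures of the discontinuity sets. We obtain limits $\Gamma$ and $\mathcal N_0$ with $\dim\Gamma\le d$ and $\dim\mathcal N_0<d$. Let $\mathcal N$ be the closure of $\mathcal N_0\cup\{z:\Gamma_z\text{ is infinite}\}$, so that $\dim\mathcal N<d$. If $z\notin\mathcal N$, the maps are eventually continuous on a fixed ball about $z$. If $\Gamma_z$ contained two points, then by the intermediate value theorem it would contain points at every intermediate distance from the first. Thus $\Gamma_z$ is a single point, which gives the claim.
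\end{proof}

\section{Proof of Theorem \ref{th:unique}}

By Girsanov's theorem and localization it suffices to take $b=0$. In this section an \emph{elliptic field} is any Borel map $A$ into the symmetric matrices with $\Lambda^{-1}\mathrm{Id}\le A\le\Lambda\,\mathrm{Id}$ for some $\Lambda$. An \emph{$A$-diffusion} is a continuous martingale $Z$ with $d\langle Z\rangle=A(Z)\,dt$. The field is \emph{well posed} if the law of an $A$-diffusion is determined by its starting point. A point is \emph{regular} if $A$ agrees a.e.\ near that point with a well posed elliptic field. We use the following classical results; see also \cite{Bass} and \cite{BP}.

\begin{enumerate}
\item[(K1)] \emph{Krylov's estimate} \cite[Chapter 2]{Kry80}. If an It\^o process $Z$ has bounded drift and $\Lambda^{-1}\mathrm{Id}\le d\langle Z\rangle/dt\le\Lambda\,\mathrm{Id}$, and $\tau$ is its exit time from a ball, then $E\int_0^\tau|f(Z)|\,dt\le C\|f\|_{L^d}$. It follows that $A$-diffusions exist. It also follows that if $A_i\to A$ a.e.\ with a common $\Lambda$, then $A_i$-diffusions with convergent starting points are tight and their limit points are $A$-diffusions.
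\item[(K2)] \emph{Localization} \cite{SV}, \cite[Section 4.6]{EK}. A point near which $A$ is continuous is regular. The law of an $A$-diffusion is unique up to its exit from an open set of regular points. If all points are regular then $A$ is well posed.
\item[(K3)] \emph{Markov selection} \cite{Kry73}. For $f\in C_c(\R^d)$ and $\lambda>0$ there are strong Markov families of $A$-diffusions that maximize, and that minimize, $E\int_0^\infty e^{-\lambda t}f(Z(t))\,dt$ from every starting point. If the maximum and minimum always agree then $A$ is well posed. For a strong Markov family, these resolvents and all bounded harmonic functions are continuous \cite{KS}.
\end{enumerate}

Say that a continuous function $u$ \emph{solves $\cL u=f$} in an open set $O$ if, from each point of $O$, there is an $A$-diffusion along which $u(Z(t))-\int_0^tf(Z)\,ds$ is a local martingale until the exit from $O$. Adding an affine function to a solution gives a solution. On an open set of regular points the notion is linear in $(u,f)$, by (K2). By (K1), if $A_i\to A$ a.e.\ with a common $\Lambda$, and solutions of $\cL_iu_i=f_i$ converge locally uniformly while $f_i\to0$ uniformly, then the limit solves $\cL u=0$. It\^o's formula shows that solutions satisfy Pucci's extremal inequalities in the viscosity sense. Hence we have the following.

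\begin{enumerate}
\item[(K4)] \emph{Krylov--Safonov estimates} \cite{KS}, \cite[Chapter 4]{CC}. Nonnegative solutions of $\cL u=0$ satisfy Harnack's inequality. There is $\gamma_0\in(0,1]$ such that solutions of $\cL u=f$ satisfy, for $\rho\le R$,
\[
\osc_{\B(x,\rho)}u\le C(\rho/R)^{\gamma_0}\Big(\osc_{\B(x,R)}u+R^2\sup|f|\Big).
\]
The constants depend only on $\Lambda$ and the dimension.
\end{enumerate}

The main step is a criterion for removing a set of irregular points. Given a subspace $T$, write $z=(z',z'')$ with $z'\in T$ and $z''\in T^\perp$.

\begin{proposition}\label{prop:remove}
Let $A$ be an elliptic field and $\Sigma$ its set of irregular points. Suppose that for each $x\in\Sigma$ there are a subspace $T\ne\R^d$ and an elliptic field $\hat A$ with the following properties.
\begin{enumerate}
\item[(i)] $\dist(\tilde x-x,T)=o(|\tilde x-x|)$ as $\tilde x\to x$ in $\Sigma$.
\item[(ii)] $A(x+rz)\to\hat A(z)$ for a.e.\ $z$ as $r\downarrow0$, and $\hat A(z)$ depends only on $z''$.
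\item[(iii)] The $T^\perp\times T^\perp$ block $A''$ of $\hat A$, regarded as a field on $T^\perp$, is regular away from the origin. If $T\ne\{0\}$ it is well posed.
\end{enumerate}
Then $A$ is well posed.
\end{proposition}

For the next two lemmas fix a point $x$ with these properties, and translate so that $x=0$. The projection $Z''$ of an $\hat A$-diffusion is an $A''$-diffusion. Let $\sigma_\rho$ be the first time that $|Z''|=\rho$. By (iii) and (K2), the function
\[
h_R(z'')\doteq P_{z''}(\sigma_R<\sigma_0),\qquad 0<|z''|\le R,
\]
does not depend on the choice of the diffusion. It solves the homogeneous equation for $A''$ in $\{0<|z''|<R\}$. Since $|Z''|$ is a submartingale, $h_R(z'')\ge|z''|/R$. Define
\begin{equation}\label{eq:alpha}
Q(R)\doteq\min_{|z''|=1}h_R(z''),\qquad \alpha\doteq\inf_{R\ge2}\frac{\log(1/Q(R))}{\log R}\in[0,1].
\end{equation}
A function $U$ has \emph{growth $\gamma$} if $|U(z)|\le C(1+|z|)^\gamma$.

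\begin{lemma}\label{lem:liouville}
There is $\gamma\in(\alpha,2)$, $\gamma\ne1$, such that every solution of $\hat\cL U=0$ on $\R^d$ with growth $\gamma$ is affine.
\end{lemma}

\begin{proof}
We first find $\gamma_1>0$ such that solutions of the homogeneous equation for $A''$ on $T^\perp$ with growth $\gamma<\alpha+\gamma_1$ are affine. If $\dim T^\perp=1$ then every solution is affine, by optional stopping. Suppose that $\dim T^\perp\ge2$, and let $U$ be a solution with $U(0)=0$. For $\rho\le R$ put
\[
M(\rho)\doteq\max_{|z''|=\rho}|U(z'')|/h_R(z'').
\]
For $0<|z''|<\rho$ we have $U(z'')=E[U(Z''(\sigma_\rho));\sigma_\rho<\sigma_0]$, and the same identity holds for $h_R$. Therefore $M(\rho)h_R\pm U$ are nonnegative solutions in the punctured ball of radius $\rho$.

The sphere of radius $\rho/2$ is connected, and $U(0)=0$ is an average of the values of $U$ on it. So $U$ vanishes at some point of this sphere. Applying Harnack's inequality to $M(\rho)h_R\pm U$ and to $h_R$, we get
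\[
M(\rho)h_R\pm U\ge cM(\rho)h_R\quad\text{on }\{|z''|=\rho/2\},
\]
with $c\in(0,1)$ independent of $\rho$ and $R$. Thus $M(\rho/2)\le2^{-\gamma_1}M(\rho)$, where $2^{-\gamma_1}=1-c$. Now fix $\rho$ and let $R=2^i\rho\to\infty$. Harnack's inequality and \eqref{eq:alpha} give $h_R\le C_\rho Q(R)\le C_\rho R^{-\alpha}$ on the sphere of radius $\rho$, and $h_R=1$ on the sphere of radius $R$. Hence
\[
\max_{|z''|=\rho}|U|\le C_\rho'R^{-\gamma_1-\alpha}\max_{|z''|=R}|U|\to0 ,
\]
and $U=0$.

Choose $\gamma\ne1$ with $\alpha<\gamma<\alpha+\min\{\gamma_0,\gamma_1\}$. If $T=\{0\}$ the proof is complete, so suppose that $T\ne\{0\}$. We claim that $\hat A$ is well posed. For an $\hat A$-diffusion we can write
\[
dZ'=\hat A_{12}(A'')^{-1}dZ''+\big(\hat A_{11}-\hat A_{12}(A'')^{-1}\hat A_{21}\big)^{1/2}dW,
\]
where the matrices are evaluated at $Z''$ and $W$ is a Brownian motion with $\langle W,Z''\rangle=0$. For a deterministic step function $f$ with compact support, change the measure by $\exp(\int f\,dW-\frac12\int|f|^2dt)$. Then $Z''$ remains an $A''$-diffusion, so by (iii) its law does not change. It follows that $W$ is independent of $Z''$, and the claim follows.

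Consequently, if $U$ is a solution and $s\in T$, then $\Delta_sU\doteq U(\cdot+s)-U$ is a solution. If $U$ has growth $\gamma'$, then by (K4) $\Delta_sU$ has growth $\gamma'-\gamma_0$. We deduce that a solution with growth $\gamma'<1$ does not depend on $z'$. For $\gamma'<0$ it vanishes by the maximum principle. In general we may assume by induction that $\Delta_sU$ does not depend on $z'$. Then $U(z+is)-U(z)=i\Delta_sU(z)$ for all integers $i$, and sublinear growth forces $\Delta_sU=0$.

Finally let $U$ have growth $\gamma$. Then $\Delta_sU$ has growth $\gamma-\gamma_0<\alpha\le1$. It is therefore a function of $z''$, which is affine by the first part of the proof and constant because it is sublinear. This constant is additive and continuous in $s$. Thus $U(z)-U(0,z'')$ is a linear function of $z'$. The function $U(0,z'')$ is then a solution with growth $\gamma$, and it is affine by the first part.
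\end{proof}

Let $\mathcal P$ be the space of constants if $\gamma<1$, and the space of affine functions if $\gamma>1$.

\begin{lemma}\label{lem:reg}
If $u$ solves $\cL u=f$ near $0$ with $f$ bounded, then
\[
\omega(r)\doteq\min_{\ell\in\mathcal P}\max_{\B_r}|u-\ell|=O(r^\gamma)\quad\text{as }r\downarrow0 .
\]
\end{lemma}

\begin{proof}
Suppose not, and fix a small $r_0$. Let $r_i$ maximize $r^{-\gamma}\omega(r)$ over $[1/i,r_0]$. Then $r_i\to0$ and $r_i^{-\gamma}\omega(r_i)\to\infty$. Let $\ell_i$ attain $\omega(r_i)$, and set
\[
U_i(z)=\frac{(u-\ell_i)(r_iz)}{\omega(r_i)} .
\]
For $1\le R\le r_0/r_i$, the distance from $U_i$ to $\mathcal P$ on $\B_R$ is at most $R^\gamma$. The best approximations on $\B_R$ and $\B_{2R}$ therefore differ by $O(R^\gamma)$ on $\B_R$. Summing over dyadic $R$, and using $\gamma>1$ in the affine case, gives $\max_{\B_R}|U_i|\le CR^\gamma$.

The function $U_i$ solves an equation for the field $A(r_i\,\cdot)$ whose right side is $O(r_i^2/\omega(r_i))$, and this tends to $0$ because $\gamma<2$. By (K4) and (ii), a subsequence converges locally uniformly to a solution $U$ of $\hat\cL U=0$ with growth $\gamma$. Lemma \ref{lem:liouville} shows that $U\in\mathcal P$. But the distance from $U$ to $\mathcal P$ on $\B_1$ equals $1$.
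\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:remove}]
Fix $f\in C_c(\R^d)$ and $\lambda>0$, and let $u_1\ge u_2$ be the maximal and minimal resolvents in (K3). They are continuous, vanish at infinity, and solve $\cL u_i=\lambda u_i-f$. Suppose that $w=u_1-u_2$ has a positive maximum, attained at a point that we take to be $0$. Put $m=w(0)-w\ge0$.

Let $O$ be a bounded open set whose closure consists of regular points at which $w>0$, and let $\tau$ be the exit time from $O$. The two Markov families agree until $\tau$, so for $z\in O$
\begin{equation}\label{eq:super}
m(z)=E_z\,m(Z(\tau))+\lambda E_z\int_0^\tau w(Z)\,dt>E_z\,m(Z(\tau)).
\end{equation}
Thus $m>0$ at all regular points near $0$. In particular $0\in\Sigma$, and the two lemmas apply at $0$.

By Lemma \ref{lem:reg} there is $\ell\in\mathcal P$, depending on $r$, with $|m-\ell|\le Cr^\gamma$ on $\B_r$. Since $m\ge0$ and $m(0)=0$, we have $\ell(0)\le Cr^\gamma$ and $\ell\ge-Cr^\gamma$ on $\B_r$. As $\ell$ is affine, $\ell\le3Cr^\gamma$ on $\B_r$, and so
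\begin{equation}\label{eq:mupper}
\max_{\B_r}m=O(r^\gamma).
\end{equation}

We next prove an incompatible lower bound. Choose $\alpha'\in(\alpha,\gamma)$. By \eqref{eq:alpha} there is $R\ge2$ with $Q(R)>R^{-\alpha'}$. For an $\hat A$-diffusion with $|Z''(0)|=1$ we have $E\sigma_R\le CR^2$. By Doob's inequality we can therefore fix $H$ so large that, for every such diffusion,
\begin{equation}\label{eq:escape}
P\Big(\sigma_R<\sigma_0,\ \max_{t\le\sigma_R}|Z'(t)-Z'(0)|<H\Big)>R^{-\alpha'} .
\end{equation}
Let $\Gamma_r=\{|z''|=r,\ |z'|\le Hr\}$. We claim that for all small $r$
\begin{equation}\label{eq:hopf}
\min_{\Gamma_r}m\ge R^{-\alpha'}\min_{\Gamma_{Rr}}m .
\end{equation}

Suppose that this fails along $r_i\to0$, with the minimum on the left attained at $r_iz_i$. Take $A$-diffusions $Z_i$ started at $r_iz_i$. By (K1) and (ii), along a subsequence $r_i^{-1}Z_i(r_i^2\,\cdot)$ converges to an $\hat A$-diffusion started in $\Gamma_1$. For this limit, \eqref{eq:escape} remains true with $\sigma_0$ replaced by $\sigma_\delta$ for some $\delta\in(0,1)$. Moreover $|Z''|$ exceeds $R$ immediately after $\sigma_R$. Consider the set of paths that enter $\{|z''|>R\}$ while staying in $\{|z''|>\delta,\ |z'|<2H\}$. It is open, and it has probability greater than $R^{-\alpha'}$ under the limit. Hence for large $i$ the process $Z_i$ leaves
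\[
O_i=r_i\{\delta<|z''|<R,\ |z'|<2H\}
\]
through $\Gamma_{Rr_i}$ with probability greater than $R^{-\alpha'}$. By (i), the closure of $O_i$ does not meet $\Sigma$ for large $i$. Then \eqref{eq:super} gives \eqref{eq:hopf} at $r_i$, a contradiction.

For small $r$ the compact set $\Gamma_r$ consists of regular points, so $\min_{\Gamma_r}m>0$. Iterating \eqref{eq:hopf} yields $\min_{\Gamma_r}m\ge cr^{\alpha'}$ along a geometric sequence $r\to0$. This contradicts \eqref{eq:mupper}. Thus $u_1=u_2$, and $A$ is well posed by (K3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:unique}]
We assume the theorem in all dimensions less than $d$, and prove the following statement by downward induction on $j$.

\begin{quote}
$(H_j)$ For every definable $\theta:\R^d\to\Theta$ there is a closed definable set $\Sigma_j$ of dimension at most $j$ whose complement is regular for every elliptic field of the form $G(x,\theta(x))$ with $G$ continuous.
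\end{quote}

Statement $(H_{d-1})$ holds by (K2), with $\Sigma_{d-1}$ the closure of the discontinuity set of $\theta$. Statement $(H_{-1})$, in which the set is empty, is the theorem. Assume $(H_j)$ for some $j\ge0$.

Suppose first that $j\ge1$. Outside a closed definable set of dimension less than $j$, the set $\Sigma_j$ coincides locally, after a permutation of coordinates, with the graph of one of finitely many definable $C^1$ maps $\psi$ on open subsets of $\R^j$. For each $\psi$ apply Lemma \ref{lem:limits}(a) to
\[
\Psi(u,\zeta,r)=\theta(u,\psi(u)+r\zeta),\qquad (u,\zeta)\in\R^j\times\R^{d-j}.
\]
The exceptional set has dimension less than $d$. So for $u$ outside a definable set of dimension less than $j$, its fiber over $u$ is a null set. For such $u$, for $x=(u,\psi(u))$, and for a.e.\ $z=(z_1,z_2)\in\R^j\times\R^{d-j}$,
\[
\theta(x+rz)=\Psi\big(u+rz_1,\ z_2-D\psi(u)z_1+o(1),\ r\big)\to\Psi\big(u,\ z_2-D\psi(u)z_1,\ 0+\big)\doteq\theta_x(z).
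\]
The map $\theta_x$ is definable and is invariant under translation by the tangent space $T$ of $\Sigma_j$ at $x$. Let $\Sigma_{j-1}$ be the closure of the set of all points of $\Sigma_j$ that we have excluded.

If $j=0$ then $\Sigma_0$ is finite. We put $\Sigma_{-1}=\emptyset$, $T=\{0\}$ and $\theta_x(z)=\lim_{r\downarrow0}\theta(x+rz)$.

Fix $G$ and a point $x_1\in\Sigma_j\setminus\Sigma_{j-1}$. Take a continuous $\chi:\R^d\to[0,1]$ that equals $1$ near $x_1$ and has compact support disjoint from $\Sigma_{j-1}$. Let
\[
\tilde G=\chi G+(1-\chi)\mathrm{Id},\qquad \tilde A(x)=\tilde G(x,\theta(x)).
\]
By $(H_j)$ and (K2), every irregular point $x$ of $\tilde A$ lies in $\Sigma_j\setminus\Sigma_{j-1}$. At such a point, (i) and (ii) of Proposition \ref{prop:remove} hold with $\hat A(z)=\tilde G(x,\theta_x(z))$. If $j\ge1$, then (iii) holds by the theorem in dimension $d-j$. If $j=0$, then $(H_0)$ applied to $\theta_x$ shows that $\hat A$ has finitely many irregular points. Since $\hat A$ is invariant under dilations, so is the set of these points. It is therefore contained in $\{0\}$, and (iii) holds again. Thus $\tilde A$ is well posed, and $x_1$ is regular for $G(x,\theta(x))$. This proves $(H_{j-1})$.
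\end{proof}

\section{Proof of Theorem \ref{th:chain}}

We use induction on $j=\max_s\dim C_s$, for all ambient families and all tame costs at once. The parameter $s$ is suppressed. All sets constructed below form definable families, and all constants are independent of $s$.

Since $(\rho^C)^{C'}=\rho^{C\cup C'}$, we may split $C$ into finitely many definable pieces and treat one at a time. Multiplying $\rho$ by a function with values in $[e^{-\eta},e^\eta]$ changes $\rho^C$ by at most the same factor, so we may assume that $\rho$ is definable. If $j\le0$ the pieces are single points or empty, and the result is clear. Let $j\ge1$.

Decompose $C$ into $C^1$ cells. Partition the cells with $j$-dimensional fibers according to the largest Pl\"ucker coordinate of the tangent plane, and decompose again. Pieces of lower dimension are covered by the induction hypothesis. We may therefore assume, after permuting coordinates, that
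\[
C=\Phi(U),\qquad \Phi(u)=(u,f(u)),
\]
where $U\subset\R^j$ is open and $f$ is $C^1$ with uniformly bounded derivative. We write $\rho(u,u')$ for $\rho(\Phi(u),\Phi(u'))$, and similarly for other costs. After multiplying $\rho$ by a constant, there is $K\ge1$ such that $|x-y|\le\rho(x,y)\le K|x-y|$, and such that $\rho(u,u')\le K|u-u'|$ whenever the segment $[u,u']$ lies in $U$.

Let $d_C$ be the restriction of $\rho^C$ to $C\times C$. It obeys the triangle inequality, so it is Lipschitz and extends to $\bar C\times\bar C$. Because
\[
\rho^C(x,y)=\min\Big\{\rho(x,y),\ \inf_{x',y'\in C}\big[\rho(x,x')+d_C(x',y')+\rho(y',y)\big]\Big\},
\]
it is enough to show that $d_C$ is tame on $C$.

Fix $\eta\in(0,1/2)$ and a finite $\eta$-net $W$ in the unit ball of $\R^j$. Put $\delta=\eta/(10K^2j|W|)$. A step from $u$ to $u'\ne u$ has \emph{type} $w\in W$ if
\[
\big|u'-u-\rho(u,u')w\big|\le\eta\,\rho(u,u').
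\]
Every step has at least one type. Let $r_w(u)\in[0,\infty]$ be the infimum of $|u'-u|$ over steps of type $w$ from $u$. Let $V$ be the set of points of $U\setminus\{0\}$ having a neighborhood on which, for each $w$, one of the following holds:
\begin{itemize}
\item $r_w\equiv\infty$;
\item $r_w$ is finite and $C^1$, and each of the inequalities $|\partial_ir_w|\le\delta$ holds either everywhere or nowhere.
\end{itemize}
The set $V$ is open and definable, and $\dim(U\setminus V)<j$ by cell decomposition. Hence
\[
B\doteq\bar C\setminus\Phi(V)
\]
is closed and has dimension less than $j$. For $u\in V$ let $h(u)=\dist(u,\R^j\setminus V)<\infty$. Following the segment from $u$ to a nearest point outside $V$ shows that
\begin{equation}\label{eq:distB}
\dist(\Phi(u),B)\le Kh(u).
\end{equation}

The first lemma says that, away from $B$, short steps can be rearranged freely.

\begin{lemma}\label{lem:macro}
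Let $u\in V$, $0<\ell\le h(u)/7$ and $|u'-u|\le2\ell$. Let $t_w\ge0$ satisfy $\sum_wt_w\le2\ell$, and suppose that $t_w=0$ unless $r_w<\delta\ell$ at some point of $\B(u,2\ell)$. Then
\begin{equation}\label{eq:macro}
d_C(u,u')\le(1+K\eta)\sum_wt_w+K\Big|u'-u-\sum_wt_ww\Big|+\eta\ell .
\end{equation}
\end{lemma}

\begin{proof}
The ball $\B(u,6\ell)$ lies in $V$. Suppose that $t_w>0$. If $|\partial_ir_w|>\delta$ throughout this ball, then $\partial_ir_w$ has constant sign there, and $r_w\ge0$ implies $r_w\ge\delta\ell$ on $\B(u,2\ell)$. This is excluded. So $|\partial_ir_w|\le\delta$ for all $i$, and
\begin{equation}\label{eq:short}
r_w<10j\delta\ell\le\ell\quad\text{on }\B(u,6\ell).
\end{equation}

Order $W$, and move from $u$ by the vectors $t_ww$ in turn. Consider one such move, from $v_0$ to $v_0+tw$ with $t=t_w>0$. The pairs $(v,T)$ that satisfy
\[
0\le T\le t,\qquad |v-v_0-Tw|\le\eta T,\qquad d_C(v_0,v)\le T
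\]
form a nonempty compact set, on which $v\in\B(u,3\ell)$. Take a pair with $T$ maximal. By \eqref{eq:short} there is a step of type $w$ from $v$ to some $v'$, with cost $T'\in(0,10Kj\delta\ell)$. The pair $(v',T+T')$ satisfies the last two constraints, so $T+T'>t$. Therefore
\[
d_C(v_0,v_0+tw)\le T+K(\eta T+t-T)\le(1+K\eta)t+10K^2j\delta\ell .
\]
Sum over $w$ and add one final step to $u'$.
\end{proof}

For $x,y\in\bar C$, let $\tau(x,y)$ be the smallest of the following quantities:
\begin{itemize}
\item $K|x-y|$;
\item $\rho(x,y)$, if $x,y\in C$;
\item the infimum of the right side of \eqref{eq:macro} over all admissible $\ell$ and $(t_w)$, if $x=\Phi(u)$ and $y=\Phi(u')$ with $u\in V$.
\end{itemize}
Let $\tau_m$ be the infimum of the sum of $\tau$ over chains in $\bar C$ with at most $m$ steps. Then $\tau_m$ is a definable cost on $\bar C$, and $\tau_m\ge d_C$. Below, $c_1$ and $c_2$ depend only on $K$.

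\begin{lemma}\label{lem:piece}
There is $m$, depending only on $\eta,\delta$ and $K$, with the following property. Let $x_0,\dots,x_q$ be a chain in $C$ with consecutive points distinct. Let $t_i$ be its $\rho$-cost up to $x_i$, and $T=t_q$. If $\dist(x_i,B)>\eta t_i$ for $0<i<q$, then $\tau_m(x_0,x_q)\le(1+c_1\eta)T$.
\end{lemma}

\begin{proof}
Let $p<q$ be the last index with $t_p\le\eta T$. Replace the chain from $x_0$ to $x_p$ by one step, at a cost of at most $K\eta T$, and keep the step from $x_p$ to $x_{p+1}$. Each remaining step starts at a point $\Phi(u)$ whose distance from $B$ exceeds $\eta^2T$. By \eqref{eq:distB}, $h(u)\ge7\ell_0$, where $\ell_0=\eta^2T/(7K)$.

Among the numbers $\ell=\delta^k\ell_0$ with $0\le k<1/\eta$, there is one for which the remaining steps with cost in $[\delta\ell,\ell)$ have total cost at most $\eta T$. Call these steps \emph{medium}, those of smaller cost \emph{short}, and those of larger cost \emph{long}. There are at most $T/\ell$ long steps, and we keep them. Cut each run between long steps into consecutive groups of total cost in $[\ell,2\ell)$, allowing the last group of a run to cost less. There are at most $3T/\ell$ groups.

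Consider a group that leads from $u$ to $u'$. All its vertices lie in $\B(u,2\ell)$. Assign a type to each of its short steps, and let $t_w$ be the total cost of those assigned type $w$. These data are admissible in Lemma \ref{lem:macro}. If $T'$ is the cost of the medium steps in the group, then $|u'-u-\sum t_ww|\le\eta\sum t_w+T'$. Hence
\[
\tau(u,u')\le(1+2K\eta)\sum_wt_w+KT'+\eta\ell .
\]
Adding all contributions gives a total of at most $(1+(4K+3)\eta)T$. The number of steps is at most $2+4T/\ell\le2+28K\eta^{-2}\delta^{-1/\eta}$.
\end{proof}

We now complete the proof. Take any chain in $C$ from $x$ to $y\ne x$, with consecutive points distinct and cumulative costs $t_i$. Set $i_0=0$. Let $i_k$ be the first index $i>i_{k-1}$ with
\[
\dist(x_i,B)\le\eta(t_i-t_{i_{k-1}}),
\]
or the last index of the chain if there is none. Lemma \ref{lem:piece} applies to each of the resulting pieces. Move each interior cut point $x_{i_k}$ to a nearest point of $B$. This adds two steps to each piece, and adds at most $2K\eta(t_{i_k}-t_{i_{k-1}})$ to the cost for each $k$. Taking the infimum over chains, we obtain
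\[
d_C\le(\tau_{m+2})^B\le(1+c_2\eta)\,d_C\quad\text{on }C\times C .
\]
Since $\dim B<j$, the middle term is tame by the induction hypothesis. As $\eta$ is arbitrary, $d_C$ is tame. \qed

\section{Block Estimates}

The next lemma is a diffusion approximation of the kind studied in \cite{KL}.

\begin{lemma}\label{lem:conv}
Let $(A_k,b_k)$ be uniformly bounded Borel coefficients with $A_k$ uniformly elliptic. Suppose that they converge to $(A,b)$ continuously off a closed null set $\mathcal N$, and that $A$ is well posed. Let $Z_k$ be either a diffusion with coefficients $(A_k,b_k)$, or the interpolation of a Markov chain with time step $h_k\to0$ and increments $h_kb_k(z)+\sqrt{h_k}\,\upsilon$. Here $\upsilon$ is conditionally centered, with covariance $A_k(z)$ and uniformly bounded fourth moment. If $Z_k(0)\to\zeta$, then $Z_k$ converges in distribution to the diffusion with coefficients $(A,b)$ started at $\zeta$.
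\end{lemma}

\begin{proof}
The processes are tight, jointly with their integrated drifts and the predictable brackets of their martingale parts. Any limit point is an It\^o process with bounded drift and uniformly elliptic covariance. By (K1) it spends no time in $\mathcal N$. In a Skorokhod representation, the coefficients evaluated along $Z_k$ therefore converge to those evaluated along the limit, for a.e.\ time. So the limit solves the martingale problem for $(A,b)$, whose solution is unique.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:clt}]
The chain $\sqrt nX^n$ has time step $1/n$, covariance $G(ry,\theta(ry))$ and drift $F(ry,\theta(ry))y$, with $r=n^{-1/2}$. By Lemma \ref{lem:limits}(a) these converge to $(A_0,b_0)$ continuously off a closed null set. The field $A_0$ is well posed by Theorem \ref{th:unique}. Apply Lemma \ref{lem:conv} with the drift truncated outside a large ball, and then let the ball grow.
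\end{proof}

We turn to moderate deviations. Until the last step of Section 8, $R_0$ is fixed and $Y^n$ denotes the truncated recursion
\begin{equation}\label{eq:trunc}
Y^n_{i+1}=Y^n_i+\frac{a(n)}{\sqrt n}\big[b(r\pi Y^n_i)+\upsilon_i(r\pi Y^n_i)\big].
\end{equation}
It agrees with the original process until it leaves $\B_{R_0}$. The process $s\mapsto Y^n(\eps s)/\eps$ is a chain of the kind in Lemma \ref{lem:conv}, with time step $1/(n\eps)=r^2\to0$. Its coefficients differ from those of $Z^\eps$ by a quantity that tends to $0$ uniformly. We observe it once per \emph{unit} of $\lfloor n\eps\rfloor$ steps, and write
\[
\delta_n\doteq\lfloor n\eps\rfloor/n=\eps(1+o(1)),\qquad S_k\doteq Y^n(k\delta_n)/\eps .
\]

The maps $\vartheta_\eps(\eps(z+\cdot))$ form a bounded definable family indexed by $(\eps,z)$. Lemma \ref{lem:limits}(b), Theorem \ref{th:unique} and Lemma \ref{lem:conv} therefore give the following compactness property.

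\begin{quote}
(C) Every sequence $(\eps_k,z_k)$ has a subsequence along which these maps converge to a definable map, continuously off a closed null set. Along it, if $\zeta_k\to\zeta$, then $Z^{\eps_k}-z_k$ started at $\zeta_k$ converges to the diffusion with the limiting coefficients started at $\zeta$. If $\eps_k=a(n_k)^2$ with $n_k\to\infty$, then $Y^{n_k}(\eps_k\,\cdot)/\eps_k-z_k$ started at $\zeta_k$ has the same limit.
\end{quote}

\begin{lemma}\label{lem:block}
There are constants $\kappa(\lambda)\ge0$, $\lambda>0$, and $C_0\ge1$ with the following properties.
\begin{enumerate}
\item[(a)] For each $\lambda$, all large $n$, and every starting point,
\[
E\exp\Big\{\frac\lambda\eps\max_{t\le\delta_n}|Y^n(t)-Y^n(0)|\Big\}\le e^{\kappa(\lambda)} .
\]
Also $E\exp\{\lambda|Z^\eps(1)-Z^\eps(0)|\}\le e^{\kappa(\lambda)}$ for all $\eps$.
\item[(b)] For all large $n$, all $\zeta$ and $z$, and all integers $k\ge\max\{1,2|z-\zeta|\}$, we have $P_\zeta(|S_k-z|\le1)\ge C_0^{-k}$.
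\item[(c)] Fix $N\ge2$ and $M<\infty$. As $n\to\infty$, uniformly over $|z'-z|\le M$ and $|\zeta-z|\le1$,
\[
E_\zeta\,g(S_{N-1}-z')\le C_0\,p^\eps_N(z,z')+o(1),\qquad
E_\zeta\,g(S_{N+1}-z')\ge C_0^{-1}p^\eps_N(z,z')-o(1).
\]
\item[(d)] The function $(\eps,z,w)\mapsto p^\eps_N(z,z+w)$ is tame on $(0,1]\times\R^d\times\B_M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Condition \ref{cond:main} gives $H_c(x,\alpha)\le C|\alpha|^2$ for $|\alpha|\le\lambda_0/2$. One unit consists of at most $r^{-2}$ steps, and each step of $Y^n/\eps$ has noise $r\upsilon_i$ and drift $O(r^2)$. Apply Doob's inequality to the exponentials of the coordinates of the martingale part, which is possible once $\lambda r$ is small. The argument for $Z^\eps$ is the same.

(b) By the support theorem \cite[Chapter I]{Bass}, there is $c>0$ such that every diffusion with our bounds on the coefficients satisfies $P(|Z(1)-Z(0)-v|<1/2)\ge2c$ for $|v|\le1$. By (C) and an argument by contradiction, $P_\zeta(|S_1-\zeta-v|<1/2)\ge c$ for all large $n$, uniformly in $\zeta$ and $|v|\le1$. Apply this $k$ times, aiming at equally spaced points on the segment from $\zeta$ to $z$.

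(c) Let $u(t,\zeta)=E_\zeta\,g(Z^\eps(t)-z')$. The parabolic Harnack inequality \cite{KS} gives
\[
u(N-1,\zeta)\le C_0u(N,z),\qquad u(N,z)\le C_0u(N+1,\zeta)
\]
for $|\zeta-z|\le1$, with $C_0$ depending only on $d$ and the bounds on the coefficients. To justify its use, apply it to mollified coefficients and pass to the limit by (K1) and Theorem \ref{th:unique}. By (C), the expectations for $S$ and for $Z^\eps$ at times $N\pm1$ differ by $o(1)$ uniformly.

(d) Let $\zeta_1,\zeta_2,\dots$ be dense in $\R^d$. For each $k$, partition the domain into finitely many definable sets on each of which $w$ and the vectors $\vartheta_\eps(\eps(z+\zeta_i))$, $i\le k$, vary by at most $1/k$. If (d) fails, then for some $\eta>0$ and every $k$ one of these sets contains two points at which the values differ by more than $\eta$. Apply (C) to both sequences of points. The two limit maps are continuous off a closed null set and agree at every $\zeta_i$ outside it, so they agree a.e. Along a further subsequence the two sequences of values then have the same limit, a contradiction.
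\end{proof}

Part (a) has two consequences. First, a union bound over the units shows that for all $\delta,T,M'>0$ there is $h>0$ such that
\begin{equation}\label{eq:mod}
\limsup_{n\to\infty}\eps\log\sup_yP_y\Big(\max_{s,t\le T,\ |t-s|\le h}|Y^n(t)-Y^n(s)|>\delta\Big)\le-M' .
\end{equation}
Second,
\begin{equation}\label{eq:tail}
p^\eps_N(z,z+w)\le\exp\{N\kappa(\lambda)-\lambda(|w|-2)\}.
\end{equation}
Given $K$ and $N$, we fix $M=M(K,N)$ so large that
\begin{equation}\label{eq:M}
N\kappa(K+1)-(K+1)(s-3)\le-K(N+s)\quad\text{for all }s\ge M .
\end{equation}

\begin{lemma}\label{lem:D}
For $K\ge\kappa(1)+4$ and $N\ge2$, the limit $D^{K,N}=\lim_{\eps\downarrow0}d_\eps$ exists.
\end{lemma}

\begin{proof}
Let $\tilde\rho_\eps(\xi,\xi')=\rho_\eps(\xi,\xi')+(\kappa(1)+3)(t'-t)$. By \eqref{eq:tail} with $\lambda=1$,
\begin{equation}\label{eq:comp}
|\xi'-\xi|\le\tilde\rho_\eps(\xi,\xi')\le2K|\xi'-\xi| ,
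\end{equation}
so $\tilde\rho$ is a cost. Put $w=(y'-y)/\eps$. By \eqref{eq:tail} and \eqref{eq:M}, the ratio $\rho_\eps/|\xi'-\xi|$ equals $K$ outside the definable set $\{t'-t=N\eps,\ |w|\le M\}$. On that set it equals
\[
\min\{K,\ -\log p/|(N,w)|\},\qquad p=p^\eps_N(y/\eps,y'/\eps),
\]
which is a continuous function of $(p,w)\in[0,1]\times\B_M$. By Lemma \ref{lem:block}(d), $\tilde\rho$ is tame. Apply Theorem \ref{th:chain} with $C=\R^{1+d}$. The term added to $\rho_\eps$ telescopes along chains, so $\eps\mapsto d_\eps(\xi,\xi')$ is tame for fixed $\xi,\xi'$. It therefore has a limit at $0$.
\end{proof}

Each of $d_\eps$, $D^{K,N}$ and $D^K$ obeys the triangle inequality, lies between $0$ and $K|\xi'-\xi|$, is invariant under time shifts, and is nondecreasing in $K$. In particular each is $K$-Lipschitz in either argument. We abbreviate $D^{K,N}((0,y),(t,y'))$ by $D^{K,N}(t,y,y')$.

For $t>0$ define
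\begin{align*}
J^-(t,y,y')&\doteq-\lim_{\delta\downarrow0}\limsup_{n\to\infty}\eps\log\sup_{|x-y|\le\delta}P_x(|Y^n(t)-y'|\le\delta),\\
J^+(t,y,y')&\doteq-\lim_{\delta\downarrow0}\lim_{\delta'\downarrow0}\liminf_{n\to\infty}\eps\log\inf_{|x-y|\le\delta'}P_x(|Y^n(t)-y'|\le\delta).
\end{align*}
Clearly $J^-\le J^+$. The next two sections show that both equal $J$. By \eqref{eq:mod}, replacing $t$ by times $t_n\to t$ does not change either quantity.

\section{Upper Bound}

\begin{lemma}\label{lem:upper}
For each $\eta\in(0,1)$ there is $C_\eta<\infty$ such that, for all admissible $K$ and $N$,
\[
J^-(t,y,y')\ge(1-\eta)D^{K,N}(t,y,y')-\frac{t}{N-1}\big(K+\log(C_\eta N^d)\big).
\]
Consequently $J^-\ge J$.
\end{lemma}

\begin{proof}
Let $\bar p(z,z')=\sup_{|\zeta-z|\le1}E_\zeta\,g(S_{N-1}-z')$. By Lemma \ref{lem:block}(a), for each $\lambda$ and all large $n$,
\begin{equation}\label{eq:pbar}
\bar p(z,z')\le\min\big\{1,\ \exp\{N\kappa(\lambda)-\lambda(|z'-z|-3)\}\big\}.
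\end{equation}
We claim that for large $n$ and all $z,z'$,
\begin{equation}\label{eq:pbar2}
\bar p(z,z')\le2C_0\exp\big\{-\eps^{-1}\rho_\eps\big((0,\eps z),(N\eps,\eps z')\big)\big\}.
\end{equation}
For $|z'-z|>M$ this follows from \eqref{eq:pbar} and \eqref{eq:M}. For $|z'-z|\le M$ it follows from Lemma \ref{lem:block}(c), because the exponential is at least $\max\{p^\eps_N(z,z'),e^{-K(N+M)}\}$.

The unit balls centered at the lattice $\mathcal Z=d^{-1/2}\mathbb Z^d$ cover $\R^d$. By \eqref{eq:pbar} with $\lambda=1$,
\begin{equation}\label{eq:entropy}
\sup_z\sum_{z'\in\mathcal Z}\bar p(z,z')^\eta\le C_\eta'N^d .
\end{equation}
Let $m=\lfloor t/((N-1)\delta_n)\rfloor$, so that $m\eps\to t/(N-1)$. Let $|x-y|\le\delta$ and $z_0=x/\eps$. By the Markov property,
\[
P_x\big(|\eps S_{m(N-1)}-y'|\le\delta\big)\le\sum\ \prod_{i=1}^m\bar p(z_{i-1},z_i),
\]
where the sum is over $z_1,\dots,z_m\in\mathcal Z$ with $|\eps z_m-y'|\le\delta+\eps$. Write $\bar p=\bar p^{\,1-\eta}\bar p^{\,\eta}$. Use \eqref{eq:pbar2} for the first factor and \eqref{eq:entropy} for the second. The points $(iN\eps,\eps z_i)$ form a chain, so the sum is at most
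\[
(2C_0C_\eta'N^d)^m\exp\Big\{-\frac{1-\eta}\eps\Big[d_\eps\big((0,y),(t,y')\big)-K\big(2\delta+\eps+|mN\eps-t|\big)\Big]\Big\}.
\]
Since $|mN\eps-t|\to t/(N-1)$, the first claim follows on sending $n\to\infty$ and then $\delta\to0$. For the second, send $N\to\infty$, then $\eta\to0$, and then $K\to\infty$.
\end{proof}

\section{Lower Bound}

\begin{lemma}\label{lem:lower}
There is $C_1<\infty$ with the following property. Let $t>0$, $D=D^{K,N}(t,y,y')$ and $e=10(t/N+D/K)$. Then
\[
J^+(t+e,y,y')\le D+C_1e .
\]
Consequently $J^+\le J$.
\end{lemma}

\begin{proof}
For each $n$ choose a chain from $(0,y)$ to $(t,y')$ with $\rho_\eps$-cost $D+o(1)$. Call a step a \emph{block} if its cost is less than $K$ times its length, and a \emph{jump} otherwise. The jumps have total length at most $D/K+o(1)$. Each block advances time by $N\eps$, so the number $m$ of blocks satisfies
\begin{equation}\label{eq:m}
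|mN\eps-t|\le D/K+o(1).
\end{equation}
Let the $i$th block lead from $\eps z_i$ to $\eps z_i'$ in space. By \eqref{eq:tail} and \eqref{eq:M}, $|z_i'-z_i|\le M$ and $p^\eps_N(z_i,z_i')\ge e^{-K(N+M)}$. By Lemma \ref{lem:block}(c), for large $n$ the chain $S$ therefore passes from any point of $\B(z_i,1)$ into $\B(z_i',2)$ in $N+1$ units with probability at least $p^\eps_N(z_i,z_i')/(2C_0)$.

Suppose that $Y^n$ starts at $x$, where $|x-y|\le t/N$. Put $z_0'=x/\eps$ and $z_{m+1}=y'/\eps$. For $0\le i\le m$, we connect $\B(z_i',2)$ to $\B(z_{i+1},1)$ by Lemma \ref{lem:block}(b), using $\lceil2|z_{i+1}-z_i'|+4\rceil$ units. The total number of units in the blocks and connections, multiplied by $\eps$, is at most
\[
m(N+1)\eps+5(m+1)\eps+2(D/K+t/N)+o(1)\le t+8t/N+6D/K+o(1).
\]
This is less than $t+e$ for large $n$, by a fixed margin. We lengthen the last connection, as Lemma \ref{lem:block}(b) permits, so that the total number of units is exactly $k=\lfloor(t+e)/\delta_n\rfloor$. By \eqref{eq:m}, for large $n$ the connections then use at most $2e/\eps$ units, and $m\le e/\eps$. The Markov property gives
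\[
P_x\big(|\eps S_k-y'|\le\eps\big)\ge C_0^{-2e/\eps}(2C_0)^{-e/\eps}\exp\{-(D+o(1))/\eps\},
\]
uniformly in $x$. This proves the first claim.

Now suppose that $J=J(t,y,y')<\infty$. For each $K$ choose $N\ge K$ with $D^{K,N}(t,y,y')\le J+1/K$. The corresponding numbers $e$ tend to $0$ as $K\to\infty$. For fixed $\delta>0$,
\[
P_x(|Y^n(t)-y'|\le2\delta)\ge P_x(|Y^n(t+e)-y'|\le\delta)-P_x(|Y^n(t+e)-Y^n(t)|>\delta).
\]
By \eqref{eq:mod}, the last term decays at an exponential rate greater than $J+1$ when $K$ is large. Sending $K\to\infty$ and then $\delta\to0$ gives $J^+(t,y,y')\le J$.
\end{proof}

\section{The Rate Function}

We complete the proof of Theorem \ref{th:mdp} in four steps.

\medskip\noindent\textbf{The LDP for the truncated process.}
Fix $0=t_0<\dots<t_m\le1$. Apply the Markov property at the times $\lfloor nt_i\rfloor/n$, and use $J^-=J^+=J$. This shows that the probabilities of small balls about $(y_1,\dots,y_m)$ under $(Y^n(t_1),\dots,Y^n(t_m))$ have matching upper and lower rates, equal to $\sum_iJ(t_i-t_{i-1},y_{i-1},y_i)$. In the lower bound the radii are chosen from the last time to the first. By \eqref{eq:mod}, $\{Y^n\}$ is exponentially tight in $C([0,1]:\R^d)$. The standard passage from finite dimensional distributions \cite[Theorems 4.1.11 and 4.6.1, Corollary 4.2.6]{DZ} gives the LDP, with
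\begin{equation}\label{eq:Isup}
I(\phi)=\sup\sum_iJ\big(t_i-t_{i-1},\phi(t_{i-1}),\phi(t_i)\big)
\end{equation}
when $\phi(0)=y_0$. The supremum is over partitions of $[0,1]$.

\medskip\noindent\textbf{Integral representation.}
Lemma \ref{lem:block}(a) gives $J(t,y,y')\ge\lambda|y'-y|-\kappa(\lambda)t$ for every $\lambda$. Hence $I(\phi)=\infty$ unless $\phi$ is absolutely continuous. The function $J$ is a supremum of continuous functions, so it is lower semicontinuous, and $L_{R_0}$ is Borel.

Let $\phi$ be absolutely continuous and put $\xi(t)=(t,\phi(t))$. We use the usual construction of the metric derivative \cite[Section 1.1]{AGS}, which does not need symmetry. For rational $q$, the function $f_q(t)=D^K(\xi(q),\xi(t))$ is absolutely continuous, with $|f_q'|\le K|\dot\xi|$. Let $m_K=\sup_qf_q'$. By the triangle inequality and continuity, for $s<t$
\[
D^K(\xi(s),\xi(t))=\sup_q\,[f_q(t)-f_q(s)]\le\int_s^tm_K .
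\]
It follows that for a.e.\ $t$
\begin{equation}\label{eq:md}
\lim_{h\downarrow0}h^{-1}D^K(\xi(t),\xi(t+h))=m_K(t).
\end{equation}
The supremum over partitions of $\sum_iD^K(\xi(t_{i-1}),\xi(t_i))$ is at most $\int_0^1m_K$. Equality follows by averaging over shifted partitions of mesh $h$ and using \eqref{eq:md} and Fatou's lemma. Let $K\to\infty$ through the integers. Since $D^K$ increases with $K$, \eqref{eq:Isup} gives
\[
I(\phi)=\int_0^1m,\qquad m\doteq\sup_Km_K .
\]
By \eqref{eq:md} and the Lipschitz property of $D^K$, we have $L_{R_0}(\phi,\dot\phi)\ge m$ a.e. If $m$ is integrable, then $J(h,\phi(t),\phi(t+h))\le\int_t^{t+h}m$, which gives the reverse inequality at a.e.\ $t$. In either case $I(\phi)=\int_0^1L_{R_0}(\phi,\dot\phi)\,dt$.

\medskip\noindent\textbf{Gaussian points.}
Let $y$ be a Gaussian point with $|y|<R_0$. Then $\vartheta_\eps(y')\to(\theta_0(y),y)$ as $(\eps,y')\to(0,y)$. Use a hat for the objects of Construction \ref{con} when $Z^\eps$ is replaced by Brownian motion with constant covariance $A_0(y)$ and drift $b_0(y)$. The arguments of Sections 5--7 apply to that process sampled at integer times. So $\hat J(1,0,\beta)$ is its large deviation rate, which is the right side of \eqref{eq:gauss}.

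Fix $K$ and $N$. By (C), $p^\eps_N(y'/\eps,y'/\eps+w)\to\hat p_N(0,w)$ as $(\eps,y')\to(0,y)$, uniformly for $|w|\le M$. By \eqref{eq:comp}, nearly optimal chains from $(0,y)$ to $(h,y+h\beta)$ have length $O(h)$. Since $\hat D^{K,N}$ is invariant under translations and homogeneous of degree one, we conclude that
\[
\lim_{h\downarrow0}h^{-1}D^{K,N}(h,y,y+h\beta)=\hat D^{K,N}(1,0,\beta).
\]
Lemma \ref{lem:upper} and the Lipschitz property now give $L_{R_0}(y,\beta)\ge\hat J(1,0,\beta)$. For the reverse inequality, apply Lemma \ref{lem:lower} with $t=h$ and $y'=y+h\beta$. Let $h\downarrow0$, then $N\to\infty$, and then $K\to\infty$. The ratio $e/h$ tends to $0$ in this iterated limit, so the velocity $h\beta/(h+e)$ tends to $\beta$. By \eqref{eq:JL}, $L_{R_0}(y,\beta)\le\hat J(1,0,\beta)$.

\medskip\noindent\textbf{Removing the truncation.}
The drift in \eqref{eq:trunc} is at most $C|Y^n_i|/n$, with $C$ independent of $R_0$. The bound on the martingale part in the proof of Lemma \ref{lem:block}(a) is also independent of $R_0$. By Gronwall's inequality, the exponential rate of decay of the probability of leaving $\B_{R_0}$ tends to infinity with $R_0$. The original and truncated processes agree until they leave this ball. Hence the original process is exponentially tight, and small balls about a path $\phi$ have the rate given by any truncation with $R_0>\max|\phi|$. This proves the LDP.

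The same reasoning applies on any time interval and from any initial point. For $R_0<R_0'$, it shows that the integrals of $L_{R_0}(\phi,\dot\phi)$ and $L_{R_0'}(\phi,\dot\phi)$ agree over every compact interval on which $|\phi|<R_0$. So we may use $L(y,\beta)=L_{\lfloor|y|\rfloor+1}(y,\beta)$ in the rate function. Construction \ref{con} involves only $\theta$, $G(0,\cdot)$, $F(0,\cdot)$ and $\bar r$, and $\bar r=1$ under the first alternative of Condition \ref{cond:scale}. This completes the proof of Theorem \ref{th:mdp}. \qed

\medskip
We close with the example announced in the introduction.

\begin{example}\label{ex:cusp}
Let $d=2$, $b=0$, $X^n_0=0$ and $\sigma>1$. Let $A=\mathrm{diag}(\sigma^2,1)$ on the cusp $\{x_1>0,\ |x_2|<x_1^2\}$, and $A=\mathrm{Id}$ elsewhere. Then $A_0=\mathrm{Id}$ a.e., and $\sqrt nX^n$ converges to standard Brownian motion. Take $a(n)=n^{-\gamma}$ with $\gamma\in(0,1/2)$ rational, and fix a large $R_0$. At a point $(y_1,0)$ with $0<y_1<R_0$, the half-width of the cusp as seen by $Z^\eps$ is
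\[
ry_1^2/\eps=n^{3\gamma-1/2}y_1^2 .
\]

If $\gamma<1/6$, every limit in (C) taken at bounded points $\eps_kz_k$ has covariance $\mathrm{Id}$ a.e. The block probabilities converge to those of Brownian motion, uniformly over such points, and $J(t,y,y')=|y'-y|^2/(2t)$.

If $\gamma>1/6$, the limits at points of the positive $y_1$-axis have covariance $\mathrm{diag}(\sigma^2,1)$. Join $(0,0)$ to $(1,e_1)$ by an arbitrarily short initial jump, followed by blocks with $z'-z=Ne_1$ and a final jump of length $O(\eps)$. In the limit each block has $-\log p^\eps_N=N/(2\sigma^2)+O(\log N)$. Hence
\[
J(1,0,e_1)\le\frac1{2\sigma^2}<\frac12 .
\]
Thus the moderate deviation rate function depends on $\gamma$, and is not determined by the central limit.
\end{example}

\begin{thebibliography}{99}

\bibitem{AH} M.~Alanyali and B.~Hajek. On large deviations of Markov processes with discontinuous statistics. \emph{Ann. Appl. Probab.} 8, 1998.

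\bibitem{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e. \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}. Birkh\"auser, 2005.

\bibitem{BC} G.~Barles and E.~Chasseigne. An illustrated guide of the modern approaches of Hamilton--Jacobi equations and control problems with discontinuities. arXiv:1812.09197.

\bibitem{Bass} R.~F.~Bass. \emph{Diffusions and Elliptic Operators}. Springer, 1998.

\bibitem{BP} R.~F.~Bass and \'E.~Pardoux. Uniqueness for diffusions with piecewise constant coefficients. \emph{Probab. Theory Related Fields} 76, 1987.

\bibitem{BDE} M.~Bou\'e, P.~Dupuis and R.~S.~Ellis. Large deviations for small noise diffusions with discontinuous statistics. \emph{Probab. Theory Related Fields} 116, 2000.

\bibitem{CC} L.~A.~Caffarelli and X.~Cabr\'e. \emph{Fully Nonlinear Elliptic Equations}. American Mathematical Society, 1995.

\bibitem{CEF} M.~C.~Cerutti, L.~Escauriaza and E.~B.~Fabes. Uniqueness for some diffusions with discontinuous coefficients. \emph{Ann. Probab.} 19, 1991.

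\bibitem{CS} T.-S.~Chiang and S.-J.~Sheu. Small perturbation of diffusions in inhomogeneous media. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 38, 2002.

\bibitem{Dem} A.~Dembo. Moderate deviations for martingales with bounded jumps. \emph{Electron. Comm. Probab.} 1, 1996.

\bibitem{DZ} A.~Dembo and O.~Zeitouni. \emph{Large Deviations Techniques and Applications}, second edition. Springer, 1998.

\bibitem{Dje} H.~Djellout. Moderate deviations for martingale differences and applications to $\phi$-mixing sequences. \emph{Stoch. Stoch. Rep.} 73, 2002.

\bibitem{vdD} L.~van den Dries. \emph{Tame Topology and O-minimal Structures}. Cambridge University Press, 1998.

\bibitem{vdD2} L.~van den Dries. Limit sets in o-minimal structures. In \emph{O-minimal Structures: Proceedings of the RAAG Summer School, Lisbon 2003}. Cuvillier, 2005.

\bibitem{DE2} P.~Dupuis and R.~S.~Ellis. The large deviation principle for a general class of queueing systems, I. \emph{Trans. Amer. Math. Soc.} 347, 1995.

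\bibitem{DE} P.~Dupuis and R.~S.~Ellis. \emph{A Weak Convergence Approach to the Theory of Large Deviations}. Wiley, 1997.

\bibitem{DEW} P.~Dupuis, R.~S.~Ellis and A.~Weiss. Large deviations for Markov processes with discontinuous statistics, I: general upper bounds. \emph{Ann. Probab.} 19, 1991.

\bibitem{DJ} P.~Dupuis and D.~Johnson. Moderate deviations for recursive stochastic algorithms. \emph{Stoch. Syst.} 5, 2015.

\bibitem{EK} S.~N.~Ethier and T.~G.~Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{Ign} I.~Ignatiouk-Robert. Large deviations for processes with discontinuous statistics. \emph{Ann. Probab.} 33, 2005.

\bibitem{KK} D.~Kim and N.~V.~Krylov. Elliptic differential equations with coefficients measurable with respect to one variable and VMO with respect to the others. \emph{SIAM J. Math. Anal.} 39, 2007.

\bibitem{Kry73} N.~V.~Krylov. On the selection of a Markov process from a system of processes and the construction of quasi-diffusion processes. \emph{Math. USSR Izv.} 7, 1973.

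\bibitem{Kry80} N.~V.~Krylov. \emph{Controlled Diffusion Processes}. Springer, 1980.

\bibitem{Kry04} N.~V.~Krylov. On weak uniqueness for some diffusions with discontinuous coefficients. \emph{Stochastic Process. Appl.} 113, 2004.

\bibitem{KL} N.~V.~Krylov and R.~Liptser. On diffusion approximation with discontinuous coefficients. \emph{Stochastic Process. Appl.} 102, 2002.

\bibitem{KS} N.~V.~Krylov and M.~V.~Safonov. A certain property of solutions of parabolic equations with measurable coefficients. \emph{Math. USSR Izv.} 16, 1981.

\bibitem{KO} K.~Kurdyka and P.~Orro. Distance g\'eod\'esique sur un sous-analytique. \emph{Rev. Mat. Univ. Complut. Madrid} 10, 1997.

\bibitem{LS} J.-M.~Lion and P.~Speissegger. A geometric proof of the definability of Hausdorff limits. \emph{Selecta Math.} 10, 2004.

\bibitem{Nad} N.~Nadirashvili. Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 24, 1997.

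\bibitem{Saf1} M.~V.~Safonov. On a weak uniqueness for some elliptic equations. \emph{Comm. Partial Differential Equations} 19, 1994.

\bibitem{Saf2} M.~V.~Safonov. Nonuniqueness for second-order elliptic equations with measurable coefficients. \emph{SIAM J. Math. Anal.} 30, 1999.

\bibitem{Sim} L.~Simon. Schauder estimates by scaling. \emph{Calc. Var. Partial Differential Equations} 5, 1997.

\bibitem{SV} D.~W.~Stroock and S.~R.~S.~Varadhan. \emph{Multidimensional Diffusion Processes}. Springer, 1979.

\end{thebibliography}

\end{document}
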